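# Henriques' convexity conjecture for amoebas, and a local obstruction to approximating positive currents by cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Henriques' conjecture that the complement of the amoeba of a variety of codimension $r$ is homologically $(r-1)$-convex. The proof works for all closed analytic sets of pure dimension and all coefficient groups. It resembles the method of Pelayo, Ratiu and Vũ Ngọc, who study a momentum map through the Morse theory of functions pulled back from its target. A weighted $L^2$ version of the argument gives a local obstruction to approximating positive currents by effective cycles. We deduce that Demailly's approximation conjecture fails in each bidimension $(d,d)$, $2\le d\le n-2$, on every projective $n$-fold, including $\mathbb P^n$, and on every Stein $n$-fold.

## 1. Introduction

Throughout, $1\le d\le n-1$ and $r=n-d$.

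### 1.1. Amoebas

Let $\operatorname{Log}:(\mathbb C^*)^n\to\mathbb R^n$ be the map $z\mapsto(\log|z_1|,\dots,\log|z_n|)$. The *amoeba* of a closed analytic set $V$ is the closed set $\operatorname{Log}V$. If $V$ is a hypersurface, the components of the complement of its amoeba are convex [GKZ].

In response to a question of Sturmfels, Henriques [He] conjectured an analogue for algebraic varieties of codimension $r$: the complement should be $(r-1)$-convex in the sense of Gromov [Gr]. This means that the map (1) below is injective for $G=\mathbb Z$.

The previously known results are as follows.

- Henriques [He] proved that (1) kills no nonzero class whose winding numbers are all nonnegative.
- Local versions are due to Mikhalkin [Mi] and Rashkovskii [Ra].
- Bushueva and Tsikh [BT] proved the conjecture for complete intersections.
- Nisse and Sottile proved analogues for coamoebas [NS1] and tropical curves [NS2]. They record the general conjecture as open.
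- Adiprasito and Babaee [AB] showed that the analogue for arbitrary positively weighted balanced fans is false.

We prove the conjecture in full.

**Theorem 1.** *Let $V\subset(\mathbb C^*)^n$ be a closed analytic set of pure codimension $r$, with amoeba $A$. For every affine $r$-plane $L\subset\mathbb R^n$ and every abelian group $G$, the map*
$$\widetilde H_{r-1}(L\setminus A;G)\longrightarrow \widetilde H_{r-1}(\mathbb R^n\setminus A;G)\tag{1}$$
*is injective.*

The set $V$ may be singular, reducible or transcendental. By the limit argument of [NS2, §3], the statement for $G=\mathbb Z$ passes to tropicalizations of all pure-dimensional varieties over the complex Puiseux field. That paper obtains it for complete intersections.

### 1.2. Positive currents

A current of bidimension $(d,d)$ is *strongly positive* if it is nonnegative on every test form whose restriction to each complex $d$-plane is nonnegative. Call it *approximable on an open set $\Omega$* if its restriction to $\Omega$ lies in the weak closure of the finite sums $\sum\lambda_j[V_j]$. Here $\lambda_j\ge0$, and the $V_j$ are closed analytic subsets of $\Omega$ of pure dimension $d$. Approximable currents form a closed convex cone, and approximability passes to smaller open sets.

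Demailly's conjecture [D1], called $\mathrm{HC}^+$ in [BH], concerns projective manifolds. It says that a strongly positive closed current is approximable whenever its class lies in the real span of the Hodge classes. Demailly proved it for $d=n-1$ and showed that it implies the Hodge conjecture.

Babaee and Huh [BH] disproved it on a specially constructed toric fourfold. Adiprasito and Babaee [AB] then found, for each $2\le d\le n-2$, some toric $n$-fold on which it fails. Both proofs apply the Hodge index theorem to the cohomology class of an extremal current. They need an intersection form with two positive eigenvalues, so they do not apply to $\mathbb P^n$, to $\mathbb C^n$, or to local approximation.

We show that the failure is local and occurs on every Kähler manifold.

**Theorem 2.** *Let $2\le d\le n-2$. There is an explicit strongly positive closed current of bidimension $(d,d)$ on $\mathbb C^n$ that is not approximable on any neighbourhood of $0$.*

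**Theorem 3.** *Let $(X,\omega)$ be any Kähler $n$-fold, compact or not, and let $2\le d\le n-2$. There is a smooth real $(r-1,r-1)$-form $U$, compactly supported in a coordinate chart, such that*
$$\Theta=\omega^r+i\partial\bar\partial U$$
*lies everywhere in the interior of the strongly positive cone and is not approximable on $X$.*

If $X$ is projective, we can choose $\omega$ so that $\Theta$ is cohomologous to a complete intersection. If $X$ is Stein, we can choose $\omega$ so that $\Theta$ is exact. Thus the conjecture fails in these bidimensions on every projective or Stein manifold, even for smooth forms. We do not settle the remaining case $d=1$, $n\ge3$.

### 1.3. The method

Pelayo, Ratiu and Vũ Ngọc [PRV] study the fibres and image of a momentum map $F$ in three steps:

1. They pull back functions from the target, and use the local structure of $F$ to exclude critical points of index and coindex one.
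2. They apply Morse theory to the squared distance from a regular level, which controls the components of that level.
3. They reach singular levels from nearby regular ones.

We use the same general idea, bounding the indices of a pulled-back function, for $\operatorname{Log}$, a momentum map for the action of the compact torus. The function pulled back is the squared distance to $L$. The index to exclude is $d+1$, and the Andreotti–Frankel bound [AF] excludes it. For Theorem 2, the same pulled-back function serves as the weight in Hörmander's estimate.

## 2. Proof of Theorem 1

We use three standard facts. We write $|C|$ for the support of a singular chain $C$.

**(M) Morse theory with boundary** [Br, La]. Let $\psi$ be a smooth function on a manifold $M$ with boundary. Let $a$ be a regular value of $\psi$ and of $\psi|_{\partial M}$, with $\{\psi\ge a\}$ compact. Suppose that in this set both functions have only nondegenerate critical points, and that $d\psi\neq0$ along $\partial M$.

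Then, up to homotopy, $M$ is obtained from $\{\psi\le a\}$ by attaching cells. There is one for each interior critical point above level $a$, and one for each critical point of $\psi|_{\partial M}$ above level $a$ at which $\nabla\psi$ points inward. The dimension of each cell is the corresponding index.

**(D) Duality** [Ha, Theorem 3.43]. Let $P$ be a compact oriented $m$-manifold whose boundary is the union of two $(m-1)$-manifolds $P_0,P_1$ meeting along their common boundary. Then $H^k(P,P_0)\cong H_{m-k}(P,P_1)$.

**(W) Winding numbers** [Bre, Theorem VI.7.8]. If $K\subset\mathbb R^r$ is closed, a class in $H_r(\mathbb R^r,\mathbb R^r\setminus K;G)$ is zero if and only if its image in $H_r(\mathbb R^r,\mathbb R^r\setminus\{y\};G)=G$ is zero for every $y\in K$.

Let $p:\mathbb R^n\to\mathbb R^d$ be a linear surjection whose fibres are the translates of $L$. Put
$$F=p\circ\operatorname{Log}|_V,\qquad \rho=|\operatorname{Log}|^2 .$$
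The pullback by $\operatorname{Log}$ of a convex function is plurisubharmonic (psh), and $\rho$ is a strictly psh exhaustion of $(\mathbb C^*)^n$. Call $z\in V$ *regular* if $V$ is smooth at $z$ and $dF_z$ is onto. Let $B_R\subset\mathbb R^n$ be the open ball of radius $R$ about $0$.

The following proposition constructs a substitute, in higher codimension, for a separating hyperplane.

**Proposition 4.** *Let $z\in V$ be regular. Put $x=\operatorname{Log}z$ and $c=p(x)$, and let $R_0>|x|$. There are $R>R_0$ and an integral $d$-cycle $\Gamma=\Delta+\Gamma'$ in $A\cup\partial B_R$ such that:*

- *$\Delta$ is a smooth $d$-disc through $x$, mapped diffeomorphically by $p$ onto a ball centred at $c$;*
- *$|\Gamma'|$ is disjoint from $p^{-1}(c)\cap B_R$.*

*Proof.* **Step 1: the function.** By Cartan's Theorem A, there is a holomorphic function $h$ on $(\mathbb C^*)^n$ that vanishes on the singular locus of $V$ and has $h(z)\ne0$. Then $V^\circ=V\cap\{h\ne0\}$ is a complex $d$-manifold.

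Choose $R>R_0$ such that $R^2$ is a regular value of $\rho|_{V^\circ}$. Then $M=V^\circ\cap\{\rho\le R^2\}$ is an oriented $2d$-manifold with boundary. Since $z$ is regular, the interior of $M$ contains a closed $d$-disc $D$ through $z$ that $F$ maps diffeomorphically onto a ball centred at $c$.

For $N>0$, define
$$\psi=N|F-c|^2+\rho+\log|h| .$$
This function is strictly psh on $V^\circ$. Its superlevel sets in $M$ are compact, because $V\cap\{\rho\le R^2\}$ is compact and $\psi\to-\infty$ along $\{h=0\}$.

Let $m=\sup_M(\rho+\log|h|)<\infty$. Then $\psi\le m$ on $M\cap F^{-1}(c)$. Since $F\neq c$ on $\partial D$, we can fix $N$ so large that $\psi>m+1$ on $\partial D$. Choose $a\in(m,m+1)$ that is a regular value of both $\psi$ and $\psi|_{\partial M}$, and put
$$P=M\cap\{\psi\ge a\},\qquad P_0=M\cap\{\psi=a\},\qquad P_1=P\cap\partial M .$$
Then $P$ is a compact manifold with corners, with boundary $P_0\cup P_1$, and
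$$\partial D\subset P,\qquad P\cap F^{-1}(c)=\varnothing.\tag{2}$$

After a generic $C^2$-small perturbation compactly supported in $\{\psi>a\}$, the function $\psi$ satisfies the hypotheses of (M). It remains strictly psh, and $P,P_0,P_1$ are unchanged.

**Step 2: no cell has dimension above $d$.** At a critical point of a strictly psh function on $V^\circ$, the real Hessian $Q$ satisfies $Q(v)+Q(iv)>0$ for $v\ne0$. A real subspace $E$ on which $Q$ is negative definite therefore has $E\cap iE=0$, so $\dim E\le d$. This bounds the index at interior critical points.

Now let $q$ be a critical point of $\psi|_{\partial M}$ at which $\nabla\psi$ points inward. Then $d\psi_q=-\lambda\,d\rho_q$ with $\lambda>0$. So $q$ is a critical point of the strictly psh function $\psi+\lambda\rho$ on $V^\circ$. On $\partial M$ this function differs from $\psi$ by a constant. Hence the Hessian of $\psi|_{\partial M}$ is a restriction of the Hessian of $\psi+\lambda\rho$, and its index is also at most $d$.

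By (D), excision and (M),
$$H_{d-1}(P,P_1;\mathbb Z)\cong H^{d+1}(P,P_0;\mathbb Z)\cong H^{d+1}(M,\{\psi\le a\};\mathbb Z)=0 .$$

**Step 3: the cycle.** It follows that $\partial D=\partial C+S$, where $C$ is a $d$-chain in $P$ and $S$ is a chain in $P_1$. Since $S=\partial(D-C)$, the chain $\operatorname{Log}_*S$ is a reduced $(d-1)$-cycle in the sphere $\partial B_R$. As $d-1<n-1$, it bounds a chain $C'$ in that sphere. Set
$$\Delta=\operatorname{Log}_*D,\qquad \Gamma'=-\operatorname{Log}_*C-C' .$$
Then $\Delta+\Gamma'$ is a cycle. The two required properties follow from the choice of $D$ and from (2). ∎

*Proof of Theorem 1.* Let $\gamma$ be a reduced $(r-1)$-cycle in $L\setminus A$ with coefficients in $G$. Suppose $\gamma=\partial Z$ for a chain $Z$ in $\mathbb R^n\setminus A$. Write also $\gamma=\partial\beta$ for a chain $\beta$ in $L$, and orient $L$.

For $y\in L\setminus|\gamma|$, let $W(y)\in H_r(L,L\setminus\{y\};G)=G$ be the class of $\beta$. The function $W$ is locally constant and vanishes outside $|\beta|$. By (W), it suffices to show that
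$$K=\{y\in L\cap A: W(y)\ne0\}$$
is empty. Suppose it is not. Note that $K$ is compact, and open in $L\cap A$.

*Moving to a regular point.* Let $z_0$ maximize $\rho$ on the compact set $V\cap\operatorname{Log}^{-1}K$. Near $z_0$, a branch of the logarithm gives a holomorphic map $\Phi$ from $V$ to $\mathbb C^d$ with $F=\operatorname{Re}\Phi$. The germ at $z_0$ of the fibre of $\Phi$ lies in $\operatorname{Log}^{-1}K$. A strictly psh function has no local maximum on an analytic germ of positive dimension, so $z_0$ is isolated in its fibre.

By semicontinuity of fibre dimension, $\Phi$ has discrete fibres near $z_0$. Since $V$ has pure dimension $d$, the map $\Phi$ has rank $d$ at a dense set of smooth points near $z_0$. Thus there are regular points $z$ arbitrarily close to $z_0$.

Put $x=\operatorname{Log}z$, and translate $L,\gamma,\beta,Z$ by $x-\operatorname{Log}z_0$. If $z$ is close enough to $z_0$, the compact set $|Z|$ still misses $A$. Keeping the same names, we now have $x\in L$ and $W(x)\ne0$.

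*The intersection number.* Choose $R_0$ with $|\beta|\cup|Z|\subset B_{R_0}$, and take $\Gamma$ from Proposition 4. Push the $n$-cycle $(\beta-Z)\times\Gamma$ forward by $(y,y')\mapsto y-y'$. The result is a cycle in $\mathbb R^n$, so its class in $H_n(\mathbb R^n,\mathbb R^n\setminus\{0\};G)=G$ is zero.

On the other hand, $|Z|$ misses $|\Gamma|$, and $|\beta|$ misses $|\Gamma'|$. So only $\beta\times\Delta$ contributes to this class. The disc $\Delta$ meets $L$ transversally and only at $x$, so the class is $\pm W(x)\ne0$. This is a contradiction. ∎

## 3. An inequality for approximable currents

Weak convergence does not control supports, so Theorem 1 cannot be applied directly to limits of cycles. We replace it by an inequality whose constant does not depend on the variety. Estimates for $\bar\partial$ on positive currents were studied earlier by Berndtsson and Sibony [BS].

Let $\omega_0=\frac i2\sum dz_j\wedge d\bar z_j$, and let $|\cdot|$ denote the pointwise Euclidean norm of forms on $\mathbb C^n$. The trace measure of a positive current $T$ of bidimension $(d,d)$ is $\sigma_T=T\wedge\omega_0^d/d!$. For $T=[V]$, it is the volume measure of $V$.

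**Proposition 5.** *Let $T$ be approximable on a ball $\Omega\subset\mathbb C^n$. Let $\varphi$ be a smooth real function on $\Omega$ with $i\partial\bar\partial\varphi\ge\omega_0$. For all test forms $\alpha$ of type $(d,0)$ and $\eta$ of type $(0,d-1)$ on $\Omega$,*
$$|\langle T,\alpha\wedge\bar\partial\eta\rangle|^2\le C_d\int|\bar\partial\alpha|^2e^{-\varphi}\,d\sigma_T\int|\bar\partial\eta|^2e^{\varphi}\,d\sigma_T,\tag{3}$$
*where $C_d$ depends only on $d$.*

*Proof.* Each of the three pairings in (3) is the value of $T$ on a fixed test form. So (3) is preserved by weak limits. By Cauchy–Schwarz, it is also preserved by nonnegative linear combinations. We may therefore assume $T=[V]$ with $V$ irreducible.

Choose $h\in\mathcal O(\Omega)$ that vanishes on the singular locus of $V$ but not on all of $V$. Then $V^\circ=V\cap\{h\ne0\}$ is a Stein manifold of full measure in $V$.

We use Hörmander's theorem in the following form [D2, Theorem VIII.6.1]. Let a Stein $d$-fold carry any Kähler metric $\omega$, and let $i\partial\bar\partial\varphi\ge\omega$. Then every $\bar\partial$-closed $(d,1)$-form $f\in L^2(e^{-\varphi})$ equals $\bar\partial v$ for some $v$ with $\int|v|^2e^{-\varphi}\le\int|f|^2e^{-\varphi}$.

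Restriction to $V^\circ$ does not increase norms. So there is a $(d,0)$-form $v$ on $V^\circ$ with
$$\bar\partial v=\bar\partial\alpha|_{V^\circ},\qquad \int_{V^\circ}|v|^2e^{-\varphi}\,d\sigma_T\le\int|\bar\partial\alpha|^2e^{-\varphi}\,d\sigma_T.\tag{4}$$
The form $\alpha-v$ is holomorphic on $V^\circ$, and square integrable over each compact subset of $\Omega$.

Let $\pi:\widetilde V\to V\cap\Omega'$ be a resolution of singularities, where $\operatorname{supp}\eta\subset\Omega'\Subset\Omega$. Square integrability of a $(d,0)$-form on a $d$-fold does not depend on the metric. Hence $\pi^*(\alpha-v)$ is locally square integrable on $\widetilde V$. It is holomorphic off a nowhere dense analytic subset, so it extends holomorphically to $\widetilde V$.

Since $\pi^*\eta$ has compact support, Stokes' theorem gives $\int_{V^\circ}(\alpha-v)\wedge\bar\partial\eta=0$. Thus
$$\langle T,\alpha\wedge\bar\partial\eta\rangle=\int_{V^\circ}v\wedge\bar\partial\eta .$$
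Now (3) follows from Cauchy–Schwarz and (4). ∎

## 4. Proof of Theorem 2

### 4.1. A balanced fan

We need a balanced fan whose projection to a plane factors through the double cover branched at the origin. The idea of using such a double cover is due to Adiprasito and Babaee [AB]. We give a small explicit example.

Consider the following thirteen vectors in $\mathbb R^4$:
$$\begin{array}{lll}
a_1=(1,1,1,0),&a_2=(1,1,-1,0),&a_3=(-2,-2,0,0),\\
b_1=(1,-1,1,0),&b_2=(1,-1,-1,0),&b_3=(-2,2,0,0),\\
q_1=(2,0,2,0),&q_2=(2,0,-2,0),&q_3=(2,0,0,0),\\
v_\pm=(0,1,0,\pm1),&w_\pm=(0,-1,\pm1,\pm1).&
\end{array}$$
Form a graph by joining each $a_j$ to $q_j,v_+,v_-$, and each $b_j$ to $q_j,w_+,w_-$. An edge $uu'$ spans the cone $\mathbb R_{\ge0}u+\mathbb R_{\ge0}u'$. Let $\Sigma_+$ be the union of the nine cones of edges at the $a_j$. Let $\Sigma_-$ be the union of the other nine, and put $\Sigma=\Sigma_+\cup\Sigma_-$.

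**Lemma 6.**

(a) *For each vertex $u$, we have $\sum_{u'\sim u}u\wedge u'=0$.*

(b) *The two ends of each edge have linearly independent projections to the $(x_1,x_2)$-plane.*

(c) *There is a continuous $s:\Sigma\to\mathbb C$ with $s^2=x_1+ix_2$ and $s(q_1/2)=1$.*

*Proof.* (a) The neighbours of $v_\pm$ sum to $0$, as do those of $w_\pm$. For $j=1,2$, the neighbours of $a_j,b_j,q_j$ sum to $2a_j,2b_j,q_j$ respectively. The neighbours of $a_3,b_3,q_3$ sum to $-a_3,-b_3,-2q_3$.

(b) This is immediate from the list.

(c) We first show that $\Sigma_+\cap\Sigma_-$ is the union of the three rays $\mathbb R_{\ge0}q_j$. Let $x\neq0$ lie in the intersection.

Suppose $x_4\ne0$. After rescaling, $x=v_\pm+\lambda a_j=w_\pm+\lambda'b_k$ with $\lambda,\lambda'\ge0$. The two expressions give $x_2=1+x_1$ and $x_2=-1-x_1$. So $x_1=-1$, which forces $j=k=3$. They then give $x_3=0$ and $x_3=\pm1$, a contradiction.

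So $x_4=0$, and $x$ lies in the cones of edges $a_jq_j$ and $b_kq_k$. The sign of $x_3$ (positive, negative or zero) forces $j=k$. The second coordinates of $a_j$ and $b_j$ have opposite signs, so $x$ lies on the ray of $q_j$.

Now assign the following values of $\arg(x_1+ix_2)$ to the vertices of $\Sigma_+$:
$$q_1,q_2\mapsto0,\qquad a_1,a_2\mapsto\tfrac\pi4,\qquad v_\pm\mapsto\tfrac\pi2,\qquad a_3\mapsto\tfrac{5\pi}4,\qquad q_3\mapsto2\pi .$$
Adjacent values differ by less than $\pi$, so they extend to a branch of the argument on each cone minus the origin. These branches take values in $[0,2\pi]$. The value $0$ occurs only on the rays of $q_1,q_2$, and the value $2\pi$ only on the ray of $q_3$. Hence they agree on overlaps and define a continuous argument $\vartheta$ on $\Sigma_+\setminus\{0\}$.

On $\Sigma_-$, use the negatives of these values, with $b_j,w_\pm$ in place of $a_j,v_\pm$. The two arguments agree modulo $4\pi$ on the three common rays. So $s=|x_1+ix_2|^{1/2}e^{i\vartheta/2}$, with $s(0)=0$, has the required properties. ∎

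### 4.2. The current

Let $2\le d\le n-2$. Embed $\mathbb R^4$ in $\mathbb R^n$ using the coordinates numbered $1,2,d+1,d+2$. Put
$$E=\operatorname{span}(e_3,\dots,e_d),\qquad A=\Sigma+E,\qquad p(x)=(x_1,\dots,x_d),$$
with $E=0$ if $d=2$. By Lemma 6(b), the map $p|_A$ is proper.

For an edge $uu'$, let
$$\xi_{uu'}=u\wedge u'\wedge e_3\wedge\dots\wedge e_d=\sum_{|I|=d}\xi^I_{uu'}e_I .$$
Orient the cone $C_{uu'}=\mathbb R_{\ge0}u+\mathbb R_{\ge0}u'+E$ by $\xi_{uu'}$. Let $m_{uu'}$ be Lebesgue measure on this cone in the basis $u,u',e_3,\dots,e_d$.

Write $z=x+iy\in\mathbb C^n$. For a test form $\Phi=i^{d^2}\sum\Phi_{IJ}\,dz_I\wedge d\bar z_J$, define
$$\langle T,\Phi\rangle=\sum_{\text{edges }uu'}\ \sum_{I,J}\xi^I_{uu'}\,\xi^J_{uu'}\iint\Phi_{IJ}(x+iy)\,dm_{uu'}(x)\,dy.\tag{5}$$
This is a tropical current in the sense of Babaee (see [BH]), written in logarithmic coordinates. We check the properties we need directly.

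The current $T$ is strongly positive, because $\sum_{I,J}\xi^I_{uu'}\xi^J_{uu'}\Phi_{IJ}$ is the coefficient of the restriction of $\Phi$ to a complex $d$-plane. Its trace measure is $d\nu(x)\,dy$, for a locally finite measure $\nu$ on $A$. Each dilation $z\mapsto\lambda z$, $\lambda>0$, sends $T$ to a positive multiple of itself.

For a form $\theta=\sum\theta_K(x)\,dx_K$ on $\mathbb R^n$, put $\theta^\sharp=\sum\theta_K(x)\,d\bar z_K$. Then $\bar\partial\theta^\sharp=\frac12(d\theta)^\sharp$.

To see that $T$ is closed, let $\Psi=\sum\Psi_{IK}\,dz_I\wedge d\bar z_K$ be a test form of type $(d,d-1)$. Put $\psi_I=\sum_K\big(\int\Psi_{IK}\,dy\big)dx_K$. The $y$-derivatives in $\bar\partial\Psi$ integrate to zero, so $\langle T,\bar\partial\Psi\rangle$ is a constant multiple of
$$\sum_{\text{edges }uu'}\sum_I\xi^I_{uu'}\int_{C_{uu'}}d\psi_I=\sum_u\sum_I\Big(\sum_{u'\sim u}\xi^I_{uu'}\Big)\int_{\mathbb R_{\ge0}u+E}\psi_I .$$
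The equality is Stokes' theorem, with $\mathbb R_{\ge0}u+E$ oriented by $u\wedge e_3\wedge\dots\wedge e_d$. The right side vanishes by Lemma 6(a). So $\bar\partial T=0$, and since $T$ is real, $dT=0$.

### 4.3. Test forms

Let $c=(1,0,\dots,0)\in\mathbb R^d$.

**Lemma 7.** *There are a real function $g$ and a real $(d-1)$-form $\theta$ on $\mathbb R^n$, both smooth and compactly supported, with the following properties at the points of $A$:*

(i) *$dg=0$ where $|p(x)-c|<\frac12$;*

(ii) *$d\theta=k\,dx_1\wedge\dots\wedge dx_d$ in $\Lambda^d(\mathbb R^n)^*$, where $k$ is continuous on $A$ and vanishes where $|p(x)-c|>\frac14$;*

(iii) *$gk\ge0$, and $gk>0$ at $q_1/2$.*

*Proof.* Let $Y=\mathbb C^*\times\mathbb R^{d-2}$, and define $\pi:Y\to\mathbb R^d$ by $\pi(s,t)=(s^2,t)$. The preimage of the open unit ball about $c$ consists of two sheets $Y_+$ and $Y_-$, with $(1,0)\in Y_+$. The map $\pi$ preserves orientation on both.

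Choose a smooth $\tau\ge0$ on $\mathbb R^d$, supported within distance $\frac14$ of $c$, with $\tau(c)>0$. Consider the form on $Y$ equal to $\pm\pi^*(\tau\,dx_1\wedge\dots\wedge dx_d)$ on $Y_\pm$ and to zero elsewhere. Its integral is zero and $Y$ is connected, so it equals $d\theta_Y$ for a compactly supported form $\theta_Y$. Choose also a real $g_Y\in C_c^\infty(Y_+)$ equal to $1$ on $Y_+\cap\{|\pi-c|\le\frac12\}$.

Extend the function $s$ of Lemma 6 to $A$ so that it is constant along $E$. Then extend it to a continuous function $\tilde s$ on $\mathbb R^n$. Put $\zeta=x_1+ix_2$ and $O=\{|\tilde s^2-\zeta|<|\zeta|\}$. This open set contains $A\cap\{\zeta\ne0\}$.

On $O$, the function $\tilde s\cdot(\zeta/\tilde s^2)^{1/2}$, with the principal branch, is a continuous square root of the nonvanishing function $\zeta$. It is therefore smooth. It agrees with $s$ on $A\cap O$, and we again call it $s$. We obtain a smooth map
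$$\tilde p=(s,x_3,\dots,x_d):O\to Y,\qquad \pi\circ\tilde p=p .$$

Since $p|_A$ is proper, $A\cap\tilde p^{-1}(\operatorname{supp}g_Y\cup\operatorname{supp}\theta_Y)$ is a compact subset of $O$. Choose a real $\chi\in C_c^\infty(O)$ equal to $1$ near this set, and put
$$g=\chi\,\tilde p^*g_Y,\qquad\theta=\chi\,\tilde p^*\theta_Y .$$
Near each point of $A\cap O$, these coincide with $\tilde p^*g_Y$ and $\tilde p^*\theta_Y$. Near each point of $A\setminus O$, they vanish. This gives (i) and (ii). It also gives $gk=\tau\circ p$ on $A\cap\tilde p^{-1}(Y_+)$ and $gk=0$ on the rest of $A$, which proves (iii). ∎

### 4.4. The contradiction

Suppose $T$ is approximable on a neighbourhood of $0$. By dilation, it is approximable on every ball about $0$. So (3) holds for all test forms on $\mathbb C^n$.

As weight we take, for $t>0$,
$$\varphi_t=t\,|p(x)-c|^2+|x|^2 .$$
It satisfies $i\partial\bar\partial\varphi_t\ge i\partial\bar\partial|x|^2=\omega_0$.

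Choose a real $\kappa\in C_c^\infty(\mathbb R^n)$ with $\int\kappa^2=1$, and put $\kappa_\varepsilon(y)=\varepsilon^{n/2}\kappa(\varepsilon y)$. Then $\|\kappa_\varepsilon\|_{L^2}=1$ and $\|d\kappa_\varepsilon\|_{L^2}=O(\varepsilon)$. Apply (3) to
$$\alpha=\kappa_\varepsilon(y)\,g(x)\,dz_1\wedge\dots\wedge dz_d,\qquad\eta=\kappa_\varepsilon(y)\,\theta^\sharp .$$

Fix $t$ and let $\varepsilon\to0$. Both $T$ and $\varphi_t$ are invariant under translations in $y$, so every term containing a derivative of $\kappa_\varepsilon$ tends to zero. By (5) and Lemma 7(ii), the limit is
$$\Lambda^2\le C\int_A|dg|^2e^{-\varphi_t}\,d\nu\int_A|d\theta|^2e^{\varphi_t}\,d\nu,\tag{6}$$
where $C$ does not depend on $t$, and
$$\Lambda=\sum_{\text{edges }uu'}\big(\xi_{uu'}^{\{1,\dots,d\}}\big)^2\int gk\,dm_{uu'} .$$

By Lemmas 6(b) and 7(iii), $\Lambda>0$. By Lemma 7(i), the first integral in (6) is $O(e^{-t/4})$. By Lemma 7(ii), the second is $O(e^{t/16})$. Letting $t\to\infty$ gives $\Lambda=0$, a contradiction. This proves Theorem 2. ∎

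## 5. Proof of Theorem 3

Choose a coordinate ball in $X$ on which $\omega=i\partial\bar\partial\varrho$, with $\varrho=|z|^2+O(|z|^3)$. After shrinking the chart, choose $\delta>0$ such that $\{\varrho\le3\delta\}$ is a compact subset of it. Let $B\subset\{\varrho<\delta\}$ be a ball about $0$.

By Theorem 2, $T$ is not approximable on $B$. Convolutions of $T$ with nonnegative mollifiers are smooth, closed and strongly positive, and they converge to $T$. The approximable currents form a closed set, so one of these convolutions, say $S$, is not approximable on $B$. By the Poincaré and Dolbeault lemmas, $S=i\partial\bar\partial U_0$ for a smooth real $(r-1,r-1)$-form $U_0$ on $\mathbb C^n$.

Next we make $\omega$ vanish on $B$. Let $f:\mathbb R\to\mathbb R$ be smooth and convex, constant on $(-\infty,\delta]$, and equal to the identity on $[2\delta,\infty)$. The function $u=f(\varrho)-\varrho$ extends by zero to $X$. The form $\omega'=\omega+i\partial\bar\partial u$ is semipositive, vanishes on $B$, and equals $\omega$ outside $\{\varrho<2\delta\}$. In particular, $\omega'^{\,r}$ is strongly positive.

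Let $\chi$ be a real cutoff function equal to $1$ near $\{\varrho\le2\delta\}$ and supported in $\{\varrho<3\delta\}$. For $\lambda>0$, put
$$\Theta_0=\omega'^{\,r}+\lambda\,i\partial\bar\partial(\chi U_0).$$
For small $\lambda$, this form is strongly positive everywhere:

- On $\{\varrho\le2\delta\}$, it equals $\omega'^{\,r}+\lambda S$.
- On the compact set $\{2\delta\le\varrho\le3\delta\}$, it is a small perturbation of $\omega^r$, which lies in the interior of the strongly positive cone.
- Elsewhere, it equals $\omega^r$.

On $B$ we have $\Theta_0=\lambda S$, so $\Theta_0$ is not approximable on $B$. By closedness, the same holds for
$$\Theta=(1-\varepsilon)\Theta_0+\varepsilon\,\omega^r$$
when $\varepsilon>0$ is small. Hence $\Theta$ is not approximable on $X$. It lies everywhere in the interior of the strongly positive cone. Finally, $\Theta=\omega^r+i\partial\bar\partial U$, where
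$$U=(1-\varepsilon)\Big(u\sum_{j=0}^{r-1}\omega'^{\,j}\wedge\omega^{r-1-j}+\lambda\chi U_0\Big)$$
is compactly supported in the chart. ∎
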